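\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{A sphere theorem for Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}

\begin{document}
\maketitle

\begin{abstract}
A Reeb flow on a closed $3$-manifold has \emph{positive rotation} if its linearization eventually turns every vector in the contact plane field through a positive angle. We show that such a flow has a contractible closed orbit of rotation number at most $2$, which gives a sharp bound on its period. If the flow is also dynamically convex, we show that the universal cover is the standard contact $3$-sphere. These are dynamical counterparts of the theorems of Bonnet--Myers and Hamilton, and they involve no metric. They follow from another result, which says that positive rotation forces the contact invariant in embedded contact homology to lie in the image of the $U$ map.
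\end{abstract}

\section{Introduction}

Fix a contact form $\lambda$ on a closed connected $3$-manifold $Y$. Write $\xi=\op{Ker}(\lambda)$, and denote the Reeb vector field by $R$ and its flow by $\phi^t$. Regard $\xi$ as a complex line bundle. We assume throughout that $c_1(\xi)$ is torsion, so that some power $\xi^{\otimes k}$ has a trivialization $\tau$. For nonzero $v\in\xi$, let $2\pi k\,\Delta(v,t)$ be the change in the argument of $(d\phi^s v)^{\otimes k}/\tau$ as $s$ runs from $0$ to $t$. Thus $\Delta(v,t)$ is the number of turns that $v$ makes in time $t$. The function $t\mapsto\min_v\Delta(v,t)$ is superadditive, so we can define
\begin{equation}
\label{eqn:kappa}
\kappa:=\lim_{t\to\infty}\frac1t\min_v\Delta(v,t)=\sup_{t>0}\frac1t\min_v\Delta(v,t).
\end{equation}
This depends only on $\lambda$ and the homotopy class of $\tau$. We say that $\lambda$ has \emph{positive rotation} if $\kappa>0$ for some $\tau$. By Lemma~\ref{lem:turn}, it is equivalent to ask that for each $v$ there is some $t>0$ with $\Delta(v,t)>0$.

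A Reeb orbit $\gamma$ of period $T$, possibly multiply covered, has a \emph{rotation number} $\rho(\gamma):=\lim_{n}\Delta(v,nT)/n$, where $v\in\xi_{\gamma(0)}$. It satisfies
\begin{equation}
\label{eqn:period}
\rho(\gamma)\ge\kappa T,
\end{equation}
and it is independent of $\tau$ when $\gamma$ is contractible. The form $\lambda$ is \emph{dynamically convex} if $\rho(\gamma)>1$ for every contractible $\gamma$. This is the usual condition that the Conley--Zehnder index be at least $3$. It holds vacuously if there are no contractible orbits.

Taubes \cite{tw} proved that every Reeb flow on $Y$ has a closed orbit. One would like to know in addition what the dynamics says about the topology of $Y$. Hofer, Wysocki and Zehnder \cite{hwz99} recognize the standard $3$-sphere from a dynamically convex flow, and Hryniewicz, Licata and Salom\~ao \cite{hls} do the same for lens spaces. Both results assume that an orbit spanning a disk of a special kind is already given. The contact sphere theorems of Etnyre--Komendarczyk--Massot \cite{ekm} and Ge--Huang \cite{gh} instead assume a compatible metric with pinched curvature. Our main theorem needs only the linearized flow, and allows $\lambda$ to be degenerate. We show:

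\begin{theorem}
\label{thm:main}
Suppose that $\kappa>0$.
\begin{enumerate}
\item[(a)] There is a contractible Reeb orbit with rotation number at most $2$, and hence with period at most $2/\kappa$.
\item[(b)] If $\lambda$ is dynamically convex, then the universal cover of $(Y,\xi)$ is the standard contact $3$-sphere.
\item[(c)] If $\tau$ trivializes $\xi$ itself and every Reeb orbit has $\rho>1$, then $(Y,\xi)$ is the standard contact $3$-sphere.
\end{enumerate}
\end{theorem}

Here $\kappa$ plays the role of a lower bound for the Ricci curvature. Both bounds in (a) are attained by the Hopf flow, and every quotient of that flow by a finite subgroup of $U(2)$ acting freely satisfies the hypotheses of (b). Part (c) is a dynamical analogue of Mumford's smoothness criterion for surface singularities; see McLean \cite{mclean} for the relation between Conley--Zehnder indices and discrepancies. Read in the other direction, the theorem produces an analogue of a geodesic ray without conjugate points.

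\begin{corollary}
\label{cor:ray}
Suppose that $\lambda$ has no contractible Reeb orbit, or more generally that $\lambda$ is dynamically convex and $(Y,\xi)$ is not covered by the standard sphere. Then for every $\tau$ there is a nonzero $v\in\xi$ with $\Delta(v,t)\le0$ for all $t\ge0$.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a statement about the contact invariant $c(\xi)$ in embedded contact homology (ECH), or equivalently in Seiberg--Witten Floer cohomology.

\begin{theorem}
\label{thm:U}
If $\kappa>0$ with respect to a trivialization of $\xi$, then $c(\xi)$ lies in the image of $U$.
\end{theorem}

Mu\~noz-Ech\'aniz \cite{me} showed that $c(\xi)$ lies in the image of $U$ when $\xi$ belongs to a $2$-sphere of contact structures whose planes at a given point sweep out a map of degree one. The mechanism in the last step of our proof is his. Positive rotation does not directly supply such a sphere of contact structures. We show that it does supply a sphere of symplectic ends, and that this is enough, even though the family is discontinuous at infinity over two points. The gradings are tracked with the absolute grading by $2$-plane fields \cite{km,cg}.

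\begin{remark}
Neither hypothesis in (b) can be dropped. The geodesic flows of flat and hyperbolic surfaces have $\kappa=0$ and no contractible orbits. The hypersurface $\{p^2+\pi|z|^2=1\}\simeq S^1\times S^2$ in $T^*S^1\times\C$ has positive rotation, and has contractible orbits with $\rho=1$.

Positive rotation is a condition on all trajectories. We have not been able to replace it by a condition on closed orbits alone. The Birkhoff sections of \cite{cge} may be useful for that purpose.
\end{remark}

\section{Embedded contact homology}

We first collect the facts about holomorphic curves that we need. In this section $\lambda$ is nondegenerate and $\tau$ trivializes $\xi$. All homology groups in this paper have $\Z/2$ coefficients.

\subsection{The contact invariant and the $U$ map}

Fix a generic admissible almost complex structure $J$ on $\R\times Y$. The ECH chain complex is generated by admissible orbit sets. Its differential $\partial$ counts $J$-holomorphic currents of ECH index $1$, and the chain map $U$ counts currents of ECH index $2$ through a given point. The empty orbit set is a cycle, whose class is $c(\xi)$. See \cite{hutchings} for details.

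A current counted by $\partial$ or $U$ is a union of covers of $\R$-invariant cylinders with an embedded curve whose Fredholm index equals the ECH index. Each component of this curve has positive Fredholm index \cite[Prop.\ 3.7]{hutchings}. A connected curve of genus $g$, with positive ends at $\gamma_1,\dots,\gamma_n$ and no negative ends, has Fredholm index
\[
2g-2+\sum_i\big(CZ(\gamma_i)+1\big),\qquad CZ(\gamma)=\lfloor\rho(\gamma)\rfloor+\lceil\rho(\gamma)\rceil .
\]
There is no Chern class term because $\tau$ is defined on all of $Y$.

\begin{lemma}
\label{lem:curve}
If $c(\xi)$ lies in the image of $U$, then $\R\times Y$ contains a connected embedded $J$-holomorphic curve with no negative ends, whose genus $g$ and positive ends $\gamma_1,\dots,\gamma_n$ satisfy $n\geq 1$ and
\begin{equation}
\label{eqn:ends}
2g+\sum_i\big(CZ(\gamma_i)+1\big)\le4.
\end{equation}
\end{lemma}

\begin{proof}
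At the chain level, $\emptyset=Ux+\partial y$ for some chains $x$ and $y$. So $U$ or $\partial$ counts a nonempty current with no negative ends. Any component of it is embedded and has Fredholm index at most $2$.
\end{proof}

\subsection{Recognizing the three-sphere}

The following combines two theorems of Hofer, Wysocki and Zehnder.

\begin{proposition}
\label{prop:hwz}
Suppose that $\lambda$ is dynamically convex, and that $\R\times Y$ contains an embedded $J$-holomorphic plane asymptotic to a simple orbit $\gamma$ with $CZ(\gamma)=3$. Then $(Y,\xi)$ is the standard contact $3$-sphere.
\end{proposition}

Indeed, by \cite{hwz95} such a plane projects to an embedded disk in $Y\setminus\gamma$ that is transverse to $R$. Hence $\gamma$ is unknotted and has self-linking number $-1$. By \cite{hwz99}, a dynamically convex form with a nondegenerate unknotted orbit of self-linking number $-1$ and index $3$ defines the tight contact structure on $S^3$.

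\section{Seiberg--Witten Floer cohomology}

We next recall the gauge theory that enters the proof of Theorem~\ref{thm:U}. We continue to assume that $\xi$ is trivial, and we work in the spin$^c$ structure $\mathfrak s_\xi$.

\subsection{The complex and its absolute grading}

The cochain complex for $\widehat{HM}^*(Y,\mathfrak s_\xi)$ is generated by the irreducible critical points of a perturbed Chern--Simons--Dirac functional, together with the boundary-unstable reducible ones \cite{km}. We denote its differential by $\delta$. Each generator $\fa$ has an absolute grading, which is a homotopy class of $2$-plane fields \cite[\S28]{km}. We use the sign convention of \cite{cg}. Since $c_1(\xi)=0$, this class is $[\xi]+j(\fa)$ for a unique integer $j(\fa)$. If $\fb$ is irreducible, the space $M(\fa,\fb)$ of trajectories from $\fa$ to $\fb$ has dimension $j(\fb)-j(\fa)$.

By \cite[Prop.\ 3.5]{tw}, we can choose the metric and perturbation so that there are no reducible generators with $j=1$ or $j=2$. The generators over any one reducible solution occupy every second grading from some point upward. Therefore
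\begin{equation}
\label{eqn:noreducibles}
\text{every reducible generator has } j\ge3 .
\end{equation}
We fix such a choice.

For a point $z$, let $L_z$ be the line bundle over gauge equivalence classes of irreducible configurations whose sections are the functions that transform under a gauge transformation $u$ by the factor $u(z)$. Fix $y\in Y$. Let $\varsigma$ be a generic section of $L_{(0,y)}$ that depends only on the restriction of a configuration to $[-1,1]\times Y$ and is nonzero on constant trajectories. In gradings at most $2$, the coefficient of $\fa$ in $U\fb$ is the number of zeros of $\varsigma$ on the $2$-dimensional space $M(\fa,\fb)$, see \cite[\S4]{kmos}.

Taubes' isomorphism between ECH and $\widehat{HM}^{-*}$ commutes with $U$ and sends the class of the empty set to the contact invariant described below \cite[Thm.\ 1.1]{taubes5}. By \cite{cg}, it also identifies $j$ with the ECH index relative to the empty set.

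\subsection{Symplectic ends}
\label{sec:afak}

Let $s$ be the $\R$ coordinate on $\R\times Y$. An almost K\"ahler structure $(g,\omega)$ on $[1,\infty)\times Y$ is \emph{asymptotically flat} if there is a proper positive function $\sigma$ with the following properties \cite[Condition 3.1]{km97}, \cite[\S2.1]{mr}:
\begin{itemize}
\item the injectivity radius at $x$ is at least a constant times $\sigma(x)$;
\item on a ball of that size, $\sigma(x)^{-2}(g,\omega)$ has bounded geometry to all orders, independently of $x$;
\item $e^{-c\sigma}$ is integrable for every $c>0$.
\end{itemize}
A family of such structures is \emph{uniform} if all of these bounds are independent of the parameter.

Suppose that $\omega$ is homotopic to $d(e^s\lambda)$ through nondegenerate forms. Clifford multiplication by $\omega$ splits the positive spinor bundle on the end as $E\oplus(E\otimes K^{-1})$, with $E$ trivial. There is a canonical configuration $(A_0,\Psi_0)$, unique up to gauge, in which $\Psi_0$ is a unit section of $E$. Extend $g$ to $\R\times Y$ so that it is cylindrical for $s\le0$. Consider the Seiberg--Witten equations that are the trajectory equations for $s\le-1$, and that for $s\ge1$ read
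\[
\tfrac12\op{cl}\big(F^+_{A^t}-F^+_{A_0^t}\big)=(\Psi\Psi^*)_0-(\Psi_0\Psi_0^*)_0,\qquad D_A^+\Psi=0 .
\]
The perturbations are cut off in between, and a further generic perturbation is added on $[-1,0]\times Y$ as in \cite[\S24.1]{km}. Let $M(\fa)$ be the space of gauge equivalence classes of solutions that are asymptotic to $\fa$ as $s\to-\infty$ and that, in some gauge, differ from $(A_0,\Psi_0)$ on the end by an element of the Sobolev space $L^2_l$, for a fixed large $l$.

These solutions are irreducible, so $M(\fa)$ is empty if $\fa$ is boundary-stable. The equations are Fredholm, and their index is computed by a relative Euler class \cite[\S3]{km97}. By the definition of the absolute grading, this gives
\begin{equation}
\label{eqn:dim}
\dim M(\fa)=-j(\fa).
\end{equation}
The spaces $M(\fa)$ are regular for generic perturbations, and the same holds for parametrized moduli spaces \cite[\S24.4]{km}. When the end is the cone over a contact structure $\eta$, the cochain
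\[
\sum_{j(\fa)=0}\#M(\fa)\,\fa
\]
represents $c(\eta)$ by definition \cite[\S6.3]{kmos}. The map induced by a strong symplectic cobordism sends the contact invariant of the convex end to that of the concave end \cite[Thm.\ 1]{echeverria}, and it commutes with $U$.

On the end, write $A=A_0+a$ and $F_a=da$, and let $\Psi=(\psi_0,\psi_1)$ according to the splitting above. Put
\[
\mathbf e=|\nabla_a\psi_0|^2+|\nabla_A\psi_1|^2+(1-|\Psi|^2)^2+|\psi_1|^2 .
\]
We will use the decay estimate of Kronheimer and Mrowka \cite[Prop.\ 3.15]{km97}, with the uniformity observed by Mrowka and Rollin \cite[\S2.2]{mr}.

\begin{proposition}
\label{prop:decay}
Consider a uniform family of asymptotically flat ends, and solutions on $\{s\ge S\}$ satisfying $|\Psi|\le C_0$ and $\int(\mathbf e+|F_a|^2)\le C_0$. Then, in a suitable gauge, $(A-A_0,\Psi-\Psi_0)$ and its derivatives are bounded by $Ce^{-c\sigma}$ outside a compact set. This set and the constants $C,c>0$ do not depend on the solution or on the member of the family.
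\end{proposition}

\begin{remark}
We recall why the constants are uniform. The proof has two parts, both local on the end. First, $\mathbf e$ tends to zero uniformly as $\sigma\to\infty$, since otherwise a pointed limit would be a nontrivial solution of finite energy on flat $\C^2$, and there is none. Second, where $\mathbf e$ is small the equations give a differential inequality with a positive mass term, on a ball of radius comparable to $\sigma$, and this gives the exponential bound. Only $C_0$ and the bounds in the definition of asymptotic flatness enter.
\end{remark}

\section{A sphere of symplectic ends}

This section turns positive rotation into symplectic geometry.

\subsection{A circle of contact forms}

\begin{lemma}
\label{lem:turn}
We have $\kappa>0$ if and only if for each nonzero $v\in\xi$ there is some $t>0$ with $\Delta(v,t)>0$.
\end{lemma}

\begin{proof}
One direction follows from \eqref{eqn:kappa}. For the other, the bundle of directions in $\xi$ is compact. So there are finitely many times $t_i>0$ and a number $c>0$ such that every $v$ satisfies $\Delta(v,t_i)\ge c$ for some $i$. Concatenating such intervals gives $\kappa\ge c/\max_i t_i$.
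\end{proof}

For the rest of this section, $\tau$ trivializes $\xi$ and $\kappa>0$.

\begin{lemma}
\label{lem:circle}
There is a smooth family of $1$-forms $\mu_\theta$, for $\theta\in\R/\Z$, such that
\[
\mu_\theta(R)=0,\qquad \mu_\theta\wedge d\mu_\theta=h_\theta\,\lambda\wedge d\lambda\quad\text{with }h_\theta>0,
\]
and such that at each point of $Y$ the loop $\theta\mapsto\mu_\theta|_\xi$ winds once around the origin.
\end{lemma}

\begin{proof}
Let $S\xi$ be the circle bundle of directions in $\xi$, and let $X$ generate the linearized flow on $S\xi$. The trivialization gives an angle function $\Theta_0:S\xi\to\R/\Z$. Choose $T$ with $\Delta(\cdot,T)>0$ everywhere, and set
\[
\Theta=\Theta_0+\frac1T\int_0^T\Delta(\cdot,t)\,dt .
\]
The function $\Theta_0+\Delta(\cdot,t)$ is the pullback of $\Theta_0$ by the time $t$ flow, so it has positive derivative along the fibers. Hence $\Theta$ restricts to an orientation preserving diffeomorphism on each fiber. Moreover $X\Theta=\Delta(\cdot,T)/T>0$.

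Let $v_\theta$ be the unit section of $\xi$ on which $\Theta=\theta$, and let $\mu_\theta=\iota_{v_\theta}d\lambda$. Then $\mu_\theta(R)=0$, and the winding number is one. Since $\mathcal L_R\mu_\theta=\iota_{[R,v_\theta]}d\lambda$, contracting $\mu_\theta\wedge d\mu_\theta$ with $R$ gives
\[
h_\theta=-d\lambda(v_\theta,[R,v_\theta]).
\]
This is the rate at which the linearized flow turns the vector $v_\theta$ relative to the vector field $v_\theta$. It is positive because $X\Theta>0$.
\end{proof}

Thus the $\mu_\theta$ are contact forms. They are a nonlinear version of the contact circles of Geiges and Gonzalo \cite{gg}.

\subsection{The ends}
\label{sec:ends}

Define functions $m_\theta$ by $\lambda\wedge d\mu_\theta=m_\theta\,\lambda\wedge d\lambda$. We have no control over these, so the forms $t\lambda+u\mu_\theta$ need not be contact. We get around this by letting $\lambda$ grow more slowly than $\mu_\theta$. Fix $\epsilon\in(0,1)$ with
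\begin{equation}
\label{eqn:epsilon}
\epsilon\, m_\theta^2<4h_\theta
\end{equation}
at every point and for every $\theta$.

Write points of $S^2$ as $b=(t,ue^{2\pi i\theta})$, with $u\ge0$ and $t^2+u^2=1$. The two points with $u=0$ are the \emph{poles}. Fix a point $b_0=(0,e^{2\pi i\theta_0})$ on the equator, and let $\eta=\op{Ker}(\mu_{\theta_0})$. On $\R\times Y$ define
\[
\beta_b=te^{\epsilon s}\lambda+ue^{s}\mu_\theta,\qquad \omega_b=d\beta_b .
\]

\begin{lemma}
\label{lem:ends}
Each $\omega_b$ is symplectic. There are compatible metrics $g_b$ on $[1,\infty)\times Y$ with the following properties.
\begin{enumerate}
\item[(i)] The ends $(g_b,\omega_b)$ form a uniform asymptotically flat family, and the end at $b_0$ is the cone over $\eta$.
\item[(ii)] The family is continuous on $S^2$ in $C^\infty_{\rm loc}$. Away from the poles it is smooth, and its derivatives in $b$ are bounded on the whole end with respect to $g_b$, locally uniformly in $b$.
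\item[(iii)] For each point $z$ of the end, the lines $E_b(z)$ form a line bundle of degree $\pm1$ over $S^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=te^{\epsilon s}$ and $q=ue^s$. Then
\begin{equation}
\label{eqn:omega}
\omega_b=ds\wedge(\epsilon p\lambda+q\mu_\theta)+p\,d\lambda+q\,d\mu_\theta .
\end{equation}
We have $\mu_\theta\wedge d\lambda=0$, because both factors annihilate $R$. Therefore
\[
\tfrac12\,\omega_b\wedge\omega_b=\big(\epsilon p^2+\epsilon m_\theta\,pq+h_\theta q^2\big)\,ds\wedge\lambda\wedge d\lambda .
\]
By \eqref{eqn:epsilon}, the quadratic form in $(p,q)$ is positive definite. So $\omega_b$ is symplectic.

For $w=(p,qe^{2\pi i\theta})\in S^2$, let $\hat\omega_w$ be the $\R$-invariant nondegenerate form given by the right hand side of \eqref{eqn:omega} with $p$ and $q$ constant. Choose compatible $\R$-invariant metrics $\hat g_w$ that are smooth in $(p,q,\theta)$ and independent of $\theta$ at the poles. We can do this so that $e^s\hat g_{b_0}$ is the usual cone metric. Now let
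\[
r_b(s)=\big(t^2e^{2\epsilon s}+u^2e^{2s}\big)^{1/2},\qquad w_b(s)=r_b(s)^{-1}\big(te^{\epsilon s},ue^{s}e^{2\pi i\theta}\big).
\]
Then $\omega_b=r_b\,\hat\omega_{w_b}$, and we set $g_b=r_b\,\hat g_{w_b}$.

The angle $\theta$ is constant along $w_b$. All $s$-derivatives of $\log r_b$, and of the latitude of $w_b$, are bounded independently of $b$. So $r_b^{-1}(g_b,\omega_b)$ has uniformly bounded geometry. Also $r_b\ge e^{\epsilon s}$ for $s\ge0$, and $\epsilon\le(\log r_b)'\le1$. This gives (i) with $\sigma=\sqrt{r_b}$. When $u$ is bounded below, the $b$-derivatives of $\log r_b$ and $w_b$ are bounded independently of $s$. This gives (ii).

For (iii), the space of metrics is contractible, so we can identify the spinor bundles of the metrics $g_b$. For a fixed metric, the eigenline $E$ identifies the sphere of unit self-dual forms at $z$ with the projective line of positive spinors. Contraction with $\partial_s$ is a homotopy equivalence from the space of positively oriented nondegenerate forms at $z$ to the nonzero covectors on $Y$. By Lemma~\ref{lem:circle}, the map $b\mapsto\iota_{\partial_s}\omega_b=\epsilon p\lambda+q\mu_\theta$ has degree $\pm1$.
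\end{proof}

If $b$ is close to a pole, the end resembles the cone over $\pm\lambda$ for a long time, but it is eventually asymptotic to the cone over $\mu_\theta$. This is why (ii) claims less at the poles.

\begin{lemma}
\label{lem:cobordism}
There is an exact symplectic cobordism with concave end $(Y,\xi)$ and convex end $(Y,\eta)$.
\end{lemma}

\begin{proof}
Consider $e^{\epsilon s}\lambda+ue^s\mu_{\theta_0}$ with $u>0$ small. Its exterior derivative is symplectic by the computation above. On $[0,1]\times Y$ the second term is small, so we can cut it off near $s=0$ and keep the derivative symplectic. On $[S,S+1]\times Y$, with $S$ large, the first term is small compared with the second. So we can cut it off near $s=S+1$.
\end{proof}

\section{Proof of theorems}

\subsection{The contact invariant lies in the image of $U$}

\begin{proof}[Proof of Theorem~\ref{thm:U}]
By Lemma~\ref{lem:cobordism} and naturality of the contact invariant, it suffices to show that $c(\eta)$ lies in the image of $U$.

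Let $M_b(\fa)$ be the moduli space of \S\ref{sec:afak} for the end $(g_b,\omega_b)$. We use the same spin$^c$ structure for all $b$, and the same equations on $s\le-1$. All the forms $\omega_b$ are homotopic through nondegenerate forms, so \eqref{eqn:dim} holds for every $b$. Set
\[
\mathcal M(\fa)=\bigcup_{b\text{ not a pole}}\{b\}\times M_b(\fa).
\]
By Lemma~\ref{lem:ends}(ii), this is the zero set of a smooth Fredholm family. Choose the perturbations continuously over $S^2$ so that $M_b(\fa)$ is regular at $b_0$ and at both poles, and so that $\mathcal M(\fa)$ is regular. Then $\mathcal M(\fa)$ is a manifold of dimension $2-j(\fa)$. We will not need a manifold structure near the poles, because the solutions that we count stay away from them. There are three steps.

\medskip
\emph{Step 1.} We bound the energy. Let $(A,\Psi)\in M_b(\fa)$, where $0\le j(\fa)\le2$ and $b\in S^2$ is arbitrary. Constants denoted by $C$ are independent of $b$ and of the solution.

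On $s\ge1$, the Weitzenb\"ock formula gives $d^*d|\Psi|^2+|\Psi|^4\le C|\Psi|^2$. The geometry is uniformly bounded, so the interior estimate for this inequality gives $|\Psi|\le C$ on $s\ge2$. There the curvature equation gives
\[
|F_a^+|\le C,\qquad |F_a^+|^2\le C\mathbf e .
\]
Integrating the Weitzenb\"ock formula against a cutoff function also bounds $\nabla_A\Psi$ in $L^2$ on compact subsets of $\{s>2\}$.

Fix $S\geq 3$ so large that the curvature and the Nijenhuis tensor of every end in the family are small on $s\ge S$. Let $\chi(s)$ be a cutoff function equal to $0$ for $s\le S$ and to $1$ for $s\ge S+1$. Put
\[
\mathcal F=\|F_a\|_{L^2([S,S+2]\times Y)}.
\]
The almost K\"ahler form of the Weitzenb\"ock formula \cite[\S3]{km97}, integrated against $\chi^2$, gives the first inequality below. The equality holds because $\omega_b=d\beta_b$ and $F_a$ decays exponentially:
\begin{equation}
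\label{eqn:endenergy}
\begin{split}
\int\chi^2\mathbf e&\le C+C\Big|\int\chi^2F_a\wedge\omega_b\Big|\\
&=C+C\Big|\int d(\chi^2)\wedge F_a\wedge\beta_b\Big|\le C(1+\mathcal F).
\end{split}
\end{equation}
In particular, $\int_{s\ge S+1}|F_a^+|^2\le C(1+\mathcal F)$.

For $S'\in[S+1,S+2]$, let $\mathcal E(S')$ be the perturbed topological energy of the solution on $(-\infty,S']\times Y$. Let $\mathcal D\ge0$ be the drop in the perturbed Chern--Simons--Dirac functional along $s\le-1$. By \cite[\S24.5]{km},
\begin{equation}
\label{eqn:analytic}
\mathcal D+\|F_{A^t}\|^2_{L^2([0,S']\times Y)}\le C\big(\mathcal E(S')+C\big).
\end{equation}
Since $c_1(\xi)=0$, the Chern--Simons functional is gauge invariant. So $\mathcal E(S')$ is a constant depending on $\fa$ plus an integral over the slice $s=S'$. This integral has three parts:
\begin{itemize}
\item a spinor term, bounded by $C\int(1+|\nabla_A\Psi|)$;
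\item a term that is affine in $a$, and is bounded by $C\int(1+|F_a|)$ because $F_{A_0^t}$ is exact;
\item the Chern--Simons integral of $a$, which by Stokes' theorem is $-\int_{s\ge S'}F_a\wedge F_a$.
\end{itemize}
Therefore
\[
\mathcal E(S')+\int_{s\ge S'}\big(|F_a^-|^2-|F_a^+|^2\big)\le C+C\int_{s=S'}\big(|F_a|+|\nabla_A\Psi|\big).
\]
For some $S'\in[S+1,S+2]$, the right hand side is at most $C(1+\mathcal F)$. Combining this with \eqref{eqn:endenergy} and \eqref{eqn:analytic} gives
\[
\mathcal D+\|F_{A^t}\|^2_{L^2([0,S']\times Y)}+\int_{s\ge S'}|F_a|^2\le C(1+\mathcal F).
\]
This inequality implies $\mathcal F^2\le C(1+\mathcal F)$, so $\mathcal F\le C$. Hence all of the quantities above are uniformly bounded, and Proposition~\ref{prop:decay} applies with uniform constants.

\medskip
\emph{Step 2.} We describe limits. Take a sequence of solutions in $M_{b_n}(\fa)$ with $0\le j(\fa)\le2$ and $b_n\to b$. The equations converge in $C^\infty_{\rm loc}$. By Step 1 and the compactness theorem of \cite[\S24.6]{km}, a subsequence converges to a possibly empty chain of trajectories from $\fa$ to some critical point $\fb$, followed by a solution on $\R\times Y$. By Proposition~\ref{prop:decay}, this last solution lies in $M_b(\fb)$. If $b$ is not a pole, the uniform decay shows that the convergence on the symplectic end is in $L^2_l$.

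No reducible critical point occurs in the chain. Indeed, $\fb$ is not boundary-stable, and regularity gives $j(\fb)\le2$. So $\fb$ is irreducible by \eqref{eqn:noreducibles}. If the chain contained a reducible, the last one would be boundary-unstable and would have grading less than $j(\fb)$. This contradicts \eqref{eqn:noreducibles}.

If $b$ is a pole, then regularity of $M_b(\fb)$ gives $j(\fa)\le j(\fb)\le0$. We conclude:
\begin{itemize}
\item[($*$)] If $j(\fa)$ is $1$ or $2$, then $M_b(\fa)$ is empty for $b$ near the poles. If $j(\fa)=0$, then solutions with $b$ tending to a pole subconverge, without breaking, to one of the finitely many solutions at that pole.
\end{itemize}
Away from the poles, the broken limits involve only irreducibles and are described by the usual gluing theorem \cite[\S24.7]{km}. Thus $\mathcal M(\fb)$ is finite when $j(\fb)=2$, and we can define
\[
x=\sum_{j(\fb)=2}\#\mathcal M(\fb)\,\fb .
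\]
Counting the ends of the $1$-manifolds $\mathcal M(\fa)$ with $j(\fa)=1$ shows that $\delta x=0$.

\medskip
\emph{Step 3.} We show that $Ux$ represents $c(\eta)$, by moving the base point that defines $U$ out along the symplectic end.

By Step 1, there is $s_1$ such that every solution with $0\le j(\fa)\le2$ has $\psi_0\ne0$ at the point $z_1=(s_1,y)$. By Lemma~\ref{lem:ends}(iii), the bundle over $S^2$ with fibers $E_b(z_1)^*$ has a continuous section $\ell_b$ that is smooth away from the poles and vanishes only at $b_0$, where it is transverse to zero. Then $\ell_b(\psi_0(z_1))$ is a section of $L_{z_1}$. It cuts out $M_{b_0}(\fa)$ transversely from $\mathcal M(\fa)$.

Choose sections $\varsigma_\nu$ of $L_{(\nu,y)}$, for $\nu\in(-\infty,s_1]$, as follows. For $\nu\le-3$, let $\varsigma_\nu$ be the translate of $\varsigma$. Let $\varsigma_{s_1}=\ell_b(\psi_0(z_1))$. For intermediate $\nu$, choose a generic homotopy that depends on $b$ and on the restriction of the configuration to $[-4,s_1+1]\times Y$. Taking $\varsigma$ generic as well, the spaces
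\[
\mathcal N(\fa)=\big\{(\nu,\mathfrak c)\in(-\infty,s_1]\times\mathcal M(\fa)\;\big|\;\varsigma_\nu(\mathfrak c)=0\big\}
\]
are manifolds of dimension $1-j(\fa)$.

We can also arrange that, for every $\nu$, the section $\varsigma_\nu$ is nonzero on the finitely many solutions at the poles with $j(\fa)=0$. This is possible because $\nu$ is one real parameter and the sections are complex valued. Recall also that $\varsigma$ is nonzero on constant trajectories. Together with ($*$), this shows that $b$ is bounded away from the poles on $\mathcal N(\fa)$ whenever $j(\fa)\ge0$.

Hence $\mathcal N(\fb)$ is finite when $j(\fb)=1$. Put $x'=\sum_{j(\fb)=1}\#\mathcal N(\fb)\,\fb$. When $j(\fa)=0$, the boundary points and ends of the $1$-manifold $\mathcal N(\fa)$ are of three kinds.
\begin{itemize}
\item The points with $\nu=s_1$ form $M_{b_0}(\fa)$.
\item At an end where $\nu$ stays bounded, a trajectory of index one breaks off, leaving a point of $\mathcal N(\fb)$ with $j(\fb)=1$. These ends count the coefficient of $\fa$ in $\delta x'$.
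\item At an end where $\nu\to-\infty$, a trajectory on which $\varsigma$ vanishes breaks off. By genericity it has index at least two. So its index is exactly two, and it leaves a point of $\mathcal M(\fb)$ with $j(\fb)=2$. These ends count the coefficient of $\fa$ in $Ux$.
\end{itemize}
Their total number is even, so
\[
\sum_{j(\fa)=0}\#M_{b_0}(\fa)\,\fa=Ux+\delta x'.
\]
The left hand side represents $c(\eta)$, and $x$ is a cocycle. This proves the theorem.
\end{proof}

\subsection{Passing to a finite cover}

Lemma~\ref{lem:curve} only produces a null-homologous collection of orbits. To obtain a contractible orbit, we use the fact that \eqref{eqn:ends} bounds the periods by the same constant in every finite cover.

\begin{proposition}
\label{prop:cover}
Suppose that $\lambda$ is nondegenerate and $\kappa>0$. Then there is a connected finite cover $Y'$ of $Y$ with the following properties.
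\begin{enumerate}
\item[(i)] The pullback of $\tau$ is the $k$-th power of a trivialization of the contact structure on $Y'$.
\item[(ii)] Every Reeb orbit in $Y'$ with $\rho\le2$ is contractible.
\item[(iii)] There is a curve in $\R\times Y'$ as in Lemma~\ref{lem:curve}, and each of its ends satisfies $1\le CZ\le3$ and $\rho<2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The $k$-th roots of $\tau$ form a finite cover of $Y$. Any connected cover that factors through this one satisfies (i). By \eqref{eqn:period}, orbits with $\rho\le2$ have period at most $2/\kappa$, so $Y$ has only finitely many of them. The group $\pi_1(Y)$ is residually finite, by \cite{hempel} and geometrization. So we can choose a finite regular cover $Y'$, satisfying (i), to which none of the noncontractible ones lifts as a closed loop. An orbit in $Y'$ with $\rho\le2$ then projects to a contractible orbit, which proves (ii).

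The pullback of $\lambda$ is nondegenerate and has the same $\kappa$. Theorem~\ref{thm:U} and Lemma~\ref{lem:curve} give a curve satisfying \eqref{eqn:ends}. Every orbit has $\rho>0$ by \eqref{eqn:period}, so $CZ\ge1$. Each summand in \eqref{eqn:ends} is therefore positive. Hence each end has $CZ\le3$, which means $\rho<2$.
\end{proof}

\subsection{Proof of main theorem}

Choose nondegenerate contact forms $\lambda_n$ for $\xi$ converging to $\lambda$ in $C^\infty$. The second expression in \eqref{eqn:kappa} shows that $\kappa(\lambda_n)\ge\kappa/2$ for large $n$. By \eqref{eqn:period}, any sequence of orbits of the $\lambda_n$ with bounded rotation numbers has bounded periods. A subsequence then converges to an orbit of $\lambda$ in the same free homotopy class, and the rotation numbers converge.

To prove (a), apply Proposition~\ref{prop:cover} to $\lambda_n$. Any end of the resulting curve projects to a contractible orbit of $\lambda_n$ with $\rho<2$. A limit of these is a contractible orbit of $\lambda$ with $\rho\le2$. Its period is at most $2/\kappa$ by \eqref{eqn:period}.

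To prove (b), note that $\lambda_n$ is dynamically convex for large $n$. Otherwise, a limit of contractible orbits with $\rho\le1$ would contradict the dynamical convexity of $\lambda$. Fix such an $n$, and take the cover $Y'$ and the curve given by Proposition~\ref{prop:cover}. The pullback of $\lambda_n$ is dynamically convex. The ends of the curve are contractible, so they have $CZ\ge3$. By \eqref{eqn:ends}, the curve is a plane asymptotic to an orbit $\gamma$ with $CZ(\gamma)=3$.

Write $\gamma$ as the $d$-fold cover of a simple orbit $\gamma_0$. Then $\rho(\gamma_0)=\rho(\gamma)/d<2$, so $\gamma_0$ is contractible by Proposition~\ref{prop:cover}(ii). Hence $\rho(\gamma_0)>1$. Since $\rho(\gamma)<2$, this forces $d=1$. By Proposition~\ref{prop:hwz}, $Y'$ is the standard contact $3$-sphere. In particular, it is the universal cover.

To prove (c), no cover is needed. For large $n$, the same limiting argument shows that every orbit of $\lambda_n$ has $\rho>1$. By Theorem~\ref{thm:U} and Lemma~\ref{lem:curve}, there is an embedded plane in $\R\times Y$ asymptotic to an orbit with $CZ=3$. That orbit is simple as before, and Proposition~\ref{prop:hwz} applies to $Y$ itself. This proves Theorem~\ref{thm:main}.

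Finally, under the hypotheses of Corollary~\ref{cor:ray}, parts (a) and (b) give $\kappa\le0$ for every $\tau$. The corollary then follows from Lemma~\ref{lem:turn}.

\end{document}
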